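\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\xv}{\mathbf{x}}
\newcommand{\yv}{\mathbf{y}}
\newcommand{\zv}{\mathbf{z}}
\newcommand{\uv}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\av}{\mathbf{a}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\ord}{ord}
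\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}

\title[Integers represented by decomposable forms]
{The number of integers represented by norm forms, discriminant forms and
decomposable forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}\label{sec:intro}

Let $F\in\Z[X_1,\ldots,X_n]$ be a form of degree $d$ in $n\geq 2$ variables.
An integer $h$ is said to be represented by $F$ if $h=F(\xv)$ for some
$\xv\in\Z^n$. For $Z>0$ we put
\[
R_F(Z):=\#\{h\in\Z:\ |h|\leq Z,\ h\text{ is represented by }F\}.
\]
The basic lower bound for this quantity in the case $n=2$ was obtained in 1938
by Erd\H{o}s and Mahler \cite{EM}.

\begin{thmalpha}\label{A}
Let $F$ be a binary form with integer coefficients, of degree $d\geq 3$ and
with non-zero discriminant. Then there is $c>0$ such that
$R_F(Z)\geq cZ^{2/d}$ for all sufficiently large $Z$.
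\end{thmalpha}

This is the true order of magnitude. After work of Hooley \cite{Hooley},
Heath-Brown \cite{HB} and others, Stewart and Xiao \cite{SX} showed that
$R_F(Z)/Z^{2/d}$ tends to a positive limit.

The natural counterparts of binary forms in more variables are the
decomposable forms, that is, the products of linear forms with algebraic
coefficients. For these, Thunder \cite{Thunder} counted the \emph{solutions}
of $|F(\xv)|\leq Z$. If their number is always finite, then it is
asymptotic to a constant times $Z^{n/d}$. To count the \emph{values} one has
to control the equation $F(\xv)=F(\yv)$. Estimates for the divisor function
give $R_F(Z)\gg Z^{n/d-\epsilon}$, and sometimes a loss does occur, as in the
multiplication table problem of Erd\H{o}s \cite{Erdos} and in the problem of
counting the norms of all integers of a number field \cite{Odoni}. As far as we
know, the analogue of Theorem \ref{A} for $n\geq 3$ has remained open, even for
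non-degenerate norm forms.

We prove this analogue for any number of variables and any degree. In fact we
determine all decomposable forms that take $\gg B^n$ distinct values at the
integral points of norm at most $B$, and it turns out that the two examples just
mentioned account for all exceptions that really depend on $n$ variables. It
follows that $R_F(Z)$ has exact order $Z^{n/d}$ for every form covered by
Thunder's theorem, other than the multiples of powers of binary quadratic forms.

Under a mild further assumption we show that a positive proportion of the
represented integers have only one representation, up to the automorphisms
of $F$. This is derived from an estimate, saving a power of $B$, for the number
of non-trivial solutions of $F(\xv)=F(\yv)$ whose common value has a divisor
slightly smaller than $B^n$. We do not obtain an asymptotic formula for
$R_F(Z)$.

The results are formulated in Section \ref{sec:results} and proved in Sections
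\ref{sec:values}--\ref{sec:unique}. Section \ref{sec:appl} deals with norm forms
and with discriminants of algebraic integers, and Section \ref{sec:comments}
with what is left open.

\section{Results}\label{sec:results}

\subsection{Results for arbitrary decomposable forms}

Constants implied by $\ll$, $\gg$ and $\asymp$ may depend on $F$, on
$\epsilon$ where it occurs, and on the parameters written as subscripts.
The numbers $B$ and $Z$ are assumed to be sufficiently large in terms of all
of these. We write $\|\cdot\|$ for the maximum norm, and put
\[
\BB(B):=\{\xv\in\Z^n:\ \|\xv\|\leq B\},\qquad
M_F(B):=\#\{F(\xv):\ \xv\in\BB(B)\}.
\]

Let $F\in\Z[X_1,\ldots,X_n]$ be a decomposable form of degree $d\geq 1$.
Scale its linear factors so that the first non-zero coefficient of each is $1$,
and let $K\subset\Cc$ be the field generated by their coefficients. This is a
finite Galois extension of $\Q$. After multiplying the factors by a common
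denominator we have
\begin{equation}\label{eq:fact}
F=c\,\ell_1^{e_1}\cdots\ell_r^{e_r},
\end{equation}
where $c\in\Q^*$, the $e_i$ are positive integers, and
$\LL=\{\ell_1,\ldots,\ell_r\}$ consists of pairwise non-proportional linear
forms with coefficients in the ring of integers $O_K$. The group $\Gal(K/\Q)$
permutes $\LL$ and preserves the multiplicities $e_i$.

The rank of $\LL$ is the dimension of its linear span. We call $\ell_i$
\emph{isolated} if it is not a linear combination of the other forms in $\LL$.
Our condition on $F$ is
\begin{equation}\label{eq:cond}
\rank\LL=n,\ \text{ and }\ e_i\neq e_j\ \text{ for any two distinct isolated
forms }\ell_i,\ell_j.
\end{equation}

\begin{thm}\label{thm:class}
Let $F\in\Z[X_1,\ldots,X_n]$ be a decomposable form.
\begin{itemize}
\item[(i)] If $F$ satisfies \eqref{eq:cond}, then $M_F(B)\asymp B^n$ and
$R_F(Z)\gg Z^{n/d}$.
\item[(ii)] If $F$ does not satisfy \eqref{eq:cond}, then $M_F(B)=o(B^n)$ as
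$B\to\infty$.
\end{itemize}
\end{thm}

A binary form with at least three pairwise non-proportional linear factors has
no isolated factor, so part (i) contains Theorem \ref{A}. We deduce part (i)
from the following more precise statement.

\begin{thm}\label{thm:tight}
Assume \eqref{eq:cond}. For every $\rho>0$ there is $T=T(F,\rho)$ with the
following property. For every sufficiently large $B$ there is a set
$\GG\subseteq\BB(B)$, omitting at most $\rho B^n$ points of $\BB(B)$, on which
$F$ takes no value more than $T$ times.
\end{thm}

\subsection{Results for forms of finite type}

Denote by $N_F(Z)$ the number of $\xv\in\Z^n$ with $|F(\xv)|\leq Z$. We say that
$F$ is of \emph{finite type} if $N_F(Z)$ is finite for every $Z$. Thunder
defines this notion by means of volumes, and proves that the two definitions
agree. We need the following consequence of \cite[Thms. 2 and 3]{Thunder},
which for irreducible binary forms goes back to Mahler \cite{Mahler}.

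\begin{thmalpha}\label{B}
Let $F\in\Z[X_1,\ldots,X_n]$ be a decomposable form of degree $d$ and of finite
type. Then the set $\{\xv\in\R^n: |F(\xv)|\leq 1\}$ has finite volume $V(F)$, and
$N_F(Z)\sim V(F)Z^{n/d}$ as $Z\to\infty$.
\end{thmalpha}

Our extension of the theorem of Erd\H{o}s and Mahler reads as follows.

\begin{thm}\label{thm:EM}
Let $F\in\Z[X_1,\ldots,X_n]$ be a decomposable form of degree $d$ and of finite
type. If $n=2$, assume that $F$ is not a constant multiple of a power of a
quadratic form. Then
\[
R_F(Z)\asymp Z^{n/d}.
\]
\end{thm}

The example $X_1^2+X_2^2$ shows that the assumption for $n=2$ cannot be dropped.

\subsection{Results on the uniqueness of representations}

A set of linear forms is called \emph{connected} if it cannot be divided into
two non-empty parts whose spans have only $0$ in common. Let
\[
\Aut F:=\{\sigma\in\mathrm{GL}_n(\Q):\ F\circ\sigma=F\},
\]
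and call $\xv,\yv\in\Z^n$ \emph{equivalent} if $\yv=\sigma\xv$ for some
$\sigma\in\Aut F$. Put
\begin{equation}\label{eq:eta}
\nu:=2\binom{n+d-1}{d},\qquad \eta:=\frac{1}{16(\nu+1)}.
\end{equation}
We consider the equation
\begin{equation}\label{eq:equal}
F(\xv)=F(\yv)\quad\text{in inequivalent }\xv,\yv\in\BB(B).
\end{equation}

\begin{thm}\label{thm:pauc}
Assume that $\LL$ is connected and that $F$ has no zero in $\Q^n$ other than
$\mathbf{0}$. Let $0<\delta<\eta$. Then the number of solutions of
\eqref{eq:equal} for which $F(\xv)$ has a square-free divisor $q$ with
\[
B^{n-\eta}\leq q\leq B^{n-\delta}
\]
is $\ll_\delta B^{n-\delta/(5n)}$.
\end{thm}

\begin{cor}\label{cor:smooth}
Under the assumptions of Theorem \ref{thm:pauc}, the number of solutions of
\eqref{eq:equal} for which $F(\xv)$ has no prime factor larger than $B^{\eta/2}$
is $\ll B^{n-\eta/(10n)}$.
\end{cor}

Following \cite{SX}, we say that $h$ is \emph{essentially represented} by $F$ if
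it is represented, and any two solutions $\xv\in\Z^n$ of $F(\xv)=h$ are
equivalent. Let $R_F^*(Z)$ be the number of such $h$ with $|h|\leq Z$.

\begin{thm}\label{thm:unique}
Assume that $F$ is of finite type and that $\LL$ is connected. Then
\[
R_F^*(Z)\asymp Z^{n/d}.
\]
\end{thm}

In the proof of Theorem \ref{thm:tight} we separate the small prime factors of
$F(\xv)$ from the large ones, as Erd\H{o}s and Mahler did. They then applied a
bound for the number of solutions of Thue equations, which we replace by
linear algebra.

The proof of Theorem \ref{thm:pauc} begins by covering the points with
$q\mid F(\xv)$ by a few lattices. For binary forms this device is used for
instance in \cite{BS}, \cite{Stewart} and \cite{BEG}, and our treatment of
lattices with a short vector is modelled on Daniel \cite{Daniel}. The new step
is to compare different moduli $q$. When written in reduced bases, the solutions
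have such small coordinates that the same set of solutions must occur for very
many $q$. This set then satisfies so many equations that it lies on a variety of
dimension at most $n$, and we conclude with a theorem of Pila \cite{Pila}.

\section{Proofs of Theorems \ref{thm:class}, \ref{thm:tight} and
\ref{thm:EM}}\label{sec:values}

None of the assertions in this section is affected if $F$ is multiplied by a
non-zero rational number, as long as its coefficients remain integral. So we
assume here that $c=1$ in \eqref{eq:fact}. For a finite set of primes $S$ and a
non-zero integer $h$, let $[h]_S$ be the largest divisor of $h$ composed of
primes from $S$. Let $S(z)$ be the set of primes $p\leq z$. We shall often use
that a proper linear subspace of $\Cc^n$ contains $\ll B^{n-1}$ points of
$\BB(B)$, with a constant depending only on $n$.

\begin{lem}\label{lem:div}
Assume that $\rank\LL=n$. Then for every non-zero integer $h$, the number of
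$\xv\in\BB(B)$ with $F(\xv)=h$ is $\ll B^\epsilon$.
\end{lem}

\begin{proof}
We may assume that $|h|\ll B^d$. The ideal generated by $\ell_i(\xv)$ divides
$h$, so there are $\ll B^\epsilon$ possibilities for it. The conjugates of the
non-zero algebraic integer $\ell_i(\xv)$ are $\ll B$, and hence the logarithms of
their absolute values are $O(\log B)$. By Dirichlet's Unit Theorem a given
ideal has $\ll(\log B)^{[K:\Q]}$ generators with this property. Finally,
$\ell_1(\xv),\ldots,\ell_r(\xv)$ determine $\xv$.
\end{proof}

\begin{lem}\label{lem:Spart}
For $2\leq z\leq B^{1/2}$ we have
\[
\sum_{\xv\in\BB(B),\ F(\xv)\neq0}\log\,[F(\xv)]_{S(z)}\ll B^n\log z.
\]
\end{lem}

\begin{proof}
Let $p\leq z$, and let $\fp$ be a prime ideal of $O_K$ above $p$, with
ramification index $e$. Fix $i$, choose a variable $X_j$ whose coefficient
$\alpha$ in $\ell_i$ is non-zero, and put $a:=\ord_\fp\alpha$. When the other
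coordinates of $\xv$ are fixed, the condition $\ord_\fp\ell_i(\xv)\geq k$ holds for
$\ll 1+Bp^{-(k-a)/e}$ values of $x_j$ with $|x_j|\leq B$. If $\ell_i(\xv)\neq0$,
then only $k\ll\log B/\log p$ can occur. For all but finitely many $p$ we
have $a=0$ and $e=1$. Summation over $k\geq1$ and over $i$ therefore gives
\[
\sum_{\xv\in\BB(B),\ F(\xv)\neq0}\ord_pF(\xv)\ll\frac{B^n}{p}
+B^{n-1}\frac{\log B}{\log p}.
\]
Now multiply by $\log p$ and sum over $p\leq z$.
\end{proof}

By dividing $\LL$ repeatedly, we obtain a partition of $\LL$ into connected sets
whose spans form a direct sum. We call these sets the \emph{components} of
$\LL$. If a component consists of a single form, then that form is isolated.
For $\tau=(\tau_1,\ldots,\tau_r)\in\Cc^r$, let $U_\tau$ be the linear subspace
consisting of those $\xv\in\Cc^n$ for which there is $\yv\in\Cc^n$ with
\[
\ell_i(\yv)=\tau_i\ell_i(\xv)\quad\text{for }i=1,\ldots,r.
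\]

\begin{lem}\label{lem:tau}
Assume that $\rank\LL=n$. If $U_\tau=\Cc^n$, then $\tau_i=\tau_j$ whenever
$\ell_i,\ell_j$ lie in the same component.
\end{lem}

\begin{proof}
The point $\yv$ is uniquely determined by $\xv$, so there is a linear map $J$
with $\ell_i\circ J=\tau_i\ell_i$ for all $i$. Thus the $\ell_i$ are eigenvectors
of the transpose of $J$. Since the eigenspaces form a direct sum, a connected
subset of $\LL$ lies in one eigenspace.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tight}]
Let $w\geq 2$ be a large number, to be chosen in terms of $F$ and $\rho$. Put
\[
\kappa:=\frac{1}{2(1+r[K:\Q])},\qquad S_0:=S(w),\qquad S:=S(B^{1/w}).
\]
Choose $C$ such that $|\ell_i(\xv)|\leq C\|\xv\|$ for all $i$ and $\xv$. Let
$\Theta$ be the set of $\tau\in K^r$ such that all conjugates of all $\tau_i$ have
absolute value at most $Cw$, and $a\tau\in O_K^r$ for some positive integer
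$a\leq B^\kappa$. By our choice of $\kappa$ we have $\#\Theta\ll_wB^{1/2}$.

We take for $\GG$ the set of $\xv\in\BB(B)$ satisfying the following conditions:
\begin{itemize}
\item[(a)] $|\ell_i(\xv)|\geq B/w$ for $i=1,\ldots,r$;
\item[(b)] $[F(\xv)]_S\leq B^\kappa$ and $[F(\xv)]_{S_0}\leq \exp(w)$;
\item[(c)] $\ord_\fp\big(\ell_1(\xv)\cdots\ell_r(\xv)\big)\leq1$ for every prime
ideal $\fp$ above a prime in $S\setminus S_0$;
\item[(d)] $\xv\notin U_\tau$ for every $\tau\in\Theta$ with $U_\tau\neq\Cc^n$.
\end{itemize}

We first estimate the number of omitted points. Condition (a) fails for
$\ll B^n/w+B^{n-1}$ points. By Lemma \ref{lem:Spart}, condition (b) fails for
$\ll B^n(\log w)/w$ of the others. Condition (d) fails for $\ll_wB^{n-1/2}$
points. As for (c), let $\fp$ lie above $p\in S\setminus S_0$. If $w$ is large
enough, then $\fp$ is unramified, and the forms $\ell_i$ are non-zero and pairwise
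non-proportional modulo $\fp$. So if $\fp^2\mid\ell_i(\xv)$, then one coordinate
of $\xv$ is determined modulo $p^2$ by the others, and if $\fp$ divides two of
the $\ell_i(\xv)$, then two coordinates are determined modulo $p$ by the others.
Since $p^2\leq B$, either event occurs for $\ll B^n/p^2$ points. Hence (c) fails
for $\ll B^n/w$ points. We can therefore fix $w$ such that, for large $B$, at
most $\rho B^n$ points are omitted.

Now let $h$ be a value of $F$ on $\GG$. By (a) it is non-zero. We divide the
points $\xv\in\GG$ with $F(\xv)=h$ into classes, according to the numbers
$\ord_\fp\ell_i(\xv)$, where $1\leq i\leq r$ and $\fp$ runs through the prime
ideals not lying above $S$. As $|h|\ll B^d$, the integer $h/[h]_S$ has
$\ll_w1$ prime factors, counted with multiplicity. So there are $\ll_w1$
classes, and it remains to show that each has $\ll_w1$ elements.

Fix a point $\xv$ in a class, let $\yv$ be any point in the same class, and put
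\[
\tau_i:=\ell_i(\yv)/\ell_i(\xv)\qquad(i=1,\ldots,r).
\]
The conjugates of $\tau_i$ are among $\tau_1,\ldots,\tau_r$, and by (a) they have
absolute value at most $Cw$. We have $\ord_\fp\tau_i=0$ if $\fp$ does not lie
above $S$, and $\ord_\fp\tau_i\geq-\ord_\fp h$ for every $\fp$. Hence
$[h]_S\tau\in O_K^r$, and (b) gives $\tau\in\Theta$. Since $\xv\in U_\tau$, it
follows from (d) and Lemma \ref{lem:tau} that $\tau$ is constant on each
component.

Let $\fp$ lie above a prime in $S\setminus S_0$, and suppose that
$\ord_\fp\tau_i<0$ for some $i$. By (c), the ideal $\fp$ divides $\ell_i(\xv)$
exactly once, and it divides neither $\ell_i(\yv)$ nor any other $\ell_k(\xv)$. In
particular $\ord_\fp h=e_i$. Applying (c) to $\yv$, we see that $\fp$ divides
$\ell_j(\yv)$ for precisely one $j$, and that $j\neq i$ and $e_j=e_i$. Thus
\[
\ord_\fp\tau_i=-1,\qquad\ord_\fp\tau_j=1,\qquad
\ord_\fp\tau_k=0\ \text{ for }k\neq i,j.
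\]
As $\tau$ is constant on components, both $\{\ell_i\}$ and $\{\ell_j\}$ are
components. This contradicts \eqref{eq:cond}.

Consequently $[h]_{S_0}\tau\in O_K^r$. By (b), the conjugates of the
coordinates of this vector have absolute value at most $Cw\exp(w)$. So there are
$\ll_w1$ possibilities for $\tau$. Since $\xv$ and $\tau$ determine $\yv$, the
theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
(i). Theorem \ref{thm:tight} with $\rho=1$ gives $M_F(B)\geq\#\GG/T\gg B^n$, and
the upper bound is trivial. Since $|F(\xv)|\ll\|\xv\|^d$, we obtain
$R_F(Z)\gg Z^{n/d}$ by taking for $B$ a small constant multiple of $Z^{1/d}$.

(ii). The space of common zeros of a Galois-stable set of linear forms is defined
over $\Q$. So a decomposable form whose factors have rank $m$ involves only $m$
variables after a unimodular substitution, and takes $\ll B^m$ values on $\BB(B)$.
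This settles the case $\rank\LL<n$.

In the remaining case there is $e$ such that the set $\II$ of isolated forms of
multiplicity $e$ has $k\geq2$ elements. This set is Galois-stable, so
$F=G^eH$, where $G:=\prod_{\ell\in\II}\ell$ and $H$ have integer coefficients. The
factors of $H$ have rank $n-k$, so $H$ takes $\ll B^{n-k}$ values on $\BB(B)$.
It suffices to show that $G$, whose values are $\ll B^k$, takes $o(B^k)$ values.

Suppose first that $\II$ is a single Galois orbit. Then the values of $G$ are
norms of integers from a fixed number field of degree $k$. A transitive
permutation group on $k\geq2$ letters contains an element without fixed points.
By Chebotarev's Density Theorem, there is therefore a set of primes $p$ of
positive density above which this field has no prime ideal of degree one. No such
$p$ divides a norm exactly once. Since the product of $1-p^{-1}+p^{-2}$ over these
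primes is zero, the norms form a set of density zero.

Otherwise $G=G_1G_2$, with integral forms of positive degrees $k_1,k_2$, and we
argue as in \cite{Erdos}. Every non-zero value of $G$ is $\pm ab$ with positive
integers $a\ll B^{k_1}$, $b\ll B^{k_2}$. By the theorem of Hardy and Ramanujan,
for all but $o(B^k)$ of these pairs the product $ab$ has at least
$\frac32\log\log B$ prime factors, counted with multiplicity. By the same
theorem, only $o(B^k)$ positive integers $\ll B^k$ have so many prime factors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:EM}]
The upper bound follows from Theorem \ref{B}. For the lower bound we verify
\eqref{eq:cond}. A form of finite type has no rational zero other than
$\mathbf 0$. Hence every Galois orbit in $\LL$ has rank $n$.

Suppose that some form in $\LL$ is isolated. Then so are its conjugates. They are
linearly independent, so they constitute a basis of the space of linear forms.
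There is no further form in $\LL$, since its expression in this basis would show
that some basis element is not isolated. Hence $F$ is a power of the norm form of
a full module in a number field of degree $n$. This module is stable under a
subgroup of finite index in the unit group. As $F$ is of finite type, the unit
group is finite. So $n=2$, and we are in the excluded case.
\end{proof}

\section{Proof of Theorem \ref{thm:pauc}}\label{sec:pauc}

We need three auxiliary facts. For a lattice $\Lambda\subseteq\Z^n$ of rank $n$,
let $\lambda_1(\Lambda)\leq\cdots\leq\lambda_n(\Lambda)$ be its successive minima
with respect to $\|\cdot\|$. The first lemma is standard in the geometry of
numbers; see for instance \cite[Lemma 1]{HB}.

\begin{lem}\label{lem:basis}
We have $\lambda_1(\Lambda)\cdots\lambda_n(\Lambda)\asymp\det\Lambda$, and
$\Lambda$ has a basis $\av_1,\ldots,\av_n$ such that
\[
\|u_1\av_1+\cdots+u_n\av_n\|\asymp\max_j|u_j|\lambda_j(\Lambda)\quad
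\text{for all }\uv\in\R^n.
\]
The implied constants depend only on $n$.
\end{lem}

It follows that
\begin{equation}\label{eq:count}
\#(\Lambda\cap\BB(B))\ll
\begin{cases}
B^n/\det\Lambda&\text{if }\lambda_n(\Lambda)\leq B,\\
\max\big(1,B/\lambda_1(\Lambda)\big)^{n-1}&\text{if }\lambda_n(\Lambda)>B.
\end{cases}
\end{equation}

\begin{lem}\label{lem:cover}
Assume that the coefficients of $F$ have greatest common divisor $1$. Let $q$ be
a square-free positive integer with $\omega(q)$ prime factors. Then
$\{\xv\in\Z^n: q\mid F(\xv)\}$ is the union of a family $\FF_q$ of at most
$r^{\omega(q)}$ lattices of rank $n$, each of determinant at least $q$.
\end{lem}

\begin{proof}
Let $p\mid q$ and let $\fp$ lie above $p$. Scale each $\ell_i$ so that the minimum
of $\ord_\fp$ on its coefficients is $0$. By Gauss' Lemma the constant in
\eqref{eq:fact} then becomes a unit at $\fp$. So the zero set of $F$ in
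$\mathbb F_p^n$ is a union of at most $r$ proper linear subspaces. Their inverse
images in $\Z^n$ are lattices whose determinants are positive powers of $p$.
Choose one of these lattices for each $p\mid q$, and take the intersection.
\end{proof}

\begin{prop}\label{prop:pila}
Let $W\subseteq\Cc^m$ be an irreducible variety defined over $\overline\Q$, of
dimension $k$ and degree $D$, and let $X\geq1$. Then $W$ has $\ll_{m,D}X^k$
integral points of norm at most $X$. If $D\geq2$, then it has
$\ll_{m,D}X^{k-1/2+\epsilon}$ such points.
\end{prop}

\begin{proof}
The first estimate is elementary. If $W$ is defined over $\Q$, then the second,
with the exponent $k-1+1/D+\epsilon$, is due to Pila \cite[Thm. A]{Pila}.
Otherwise the integral points lie in the intersection of $W$ with a different
conjugate variety, and we apply the first estimate to the components of this
intersection.
\end{proof}

We now assume the hypotheses of Theorem \ref{thm:pauc}. They imply that
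$\rank\LL=n$, and that $F(\xv)\neq0$ for every solution of \eqref{eq:equal}.
We may divide $F$ by its content, and $q$ by its greatest common divisor with the
content. Hence we may assume that Lemma \ref{lem:cover} applies, at the cost of
enlarging the range for $q$ by a constant factor. We cover this range by
$\ll\log B$ intervals $[Q,2Q)$ and fix one of them. From now on, $q$ denotes a
square-free integer in $[Q,2Q)$. Put
\[
Y:=BQ^{-1/n},\qquad X:=Y^{1+1/(4n)},\qquad L:=B/X.
\]
Then
\begin{equation}\label{eq:param}
B^{\delta/n}\ll Y\leq X\ll B^{2\eta/n},\qquad
L^n=QY^{-1/4},\qquad QX^n=B^nY^{1/4}.
\end{equation}
We have $\#\FF_q\ll B^\epsilon$. The value of $\epsilon$ may change from one
occurrence to the next. We call a lattice $\Lambda$ \emph{balanced} if
\[
L\leq\lambda_1(\Lambda)\leq\lambda_n(\Lambda)\leq B.
\]

\begin{lem}\label{lem:unbal}
The number of points of $\BB(B)$ that lie in an unbalanced lattice from some
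$\FF_q$ is $\ll B^{n+\epsilon}Y^{-1/4}$.
\end{lem}

\begin{proof}
Let $\mu(q)$ be the minimum of $\lambda_1(\Lambda)$ over $\Lambda\in\FF_q$, and
let $1\leq M\leq L$. If $M\leq\mu(q)<2M$, then $q$ divides $F(\zv)$ for some
non-zero $\zv\in\BB(2M)$. Since $F(\zv)\neq0$, there are $\ll M^nB^\epsilon$ such
$q$. For each of them, by \eqref{eq:count}, the lattices in $\FF_q$ contain
altogether $\ll B^\epsilon\big(B^n/Q+(B/M)^{n-1}\big)$ points of $\BB(B)$. Letting
$M$ run through the powers of $2$, we find that the moduli with $\mu(q)<L$
account for
\[
\ll B^\epsilon\big(L^nB^n/Q+LB^{n-1}\big)=B^{n+\epsilon}\big(Y^{-1/4}+X^{-1}\big)
\]
points. If $\mu(q)\geq L$, then an unbalanced $\Lambda\in\FF_q$ has
$\lambda_n(\Lambda)>B$, and contains $\ll X^{n-1}$ points of $\BB(B)$. These moduli
account for $\ll B^\epsilon QX^{n-1}=B^{n+\epsilon}Y^{1/4}X^{-1}$ points. As
$X\geq Y\geq 1$, the lemma follows.
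\end{proof}

Let $\TT$ be the set of triples $t=(q,\Lambda,\Lambda')$, where $\Lambda,\Lambda'$
are balanced lattices from $\FF_q$. Then $\#\TT\ll QB^\epsilon$. For $t\in\TT$, let
$A_t$ and $A_t'$ be matrices whose columns are bases of $\Lambda$ and $\Lambda'$ as
in Lemma \ref{lem:basis}. Their entries are $\ll B$. Further, there is $C_1$,
depending only on $n$, such that each of the inequalities $\|A_t\uv\|\leq B$ and
$\|A_t'\uv\|\leq B$ implies $\|\uv\|\leq C_1X$. Put
\begin{align*}
\Omega&:=\{(\uv,\vv)\in\Z^n\times\Z^n:\ 0<\|\uv\|\leq C_1X,\
0<\|\vv\|\leq C_1X\},\\
\PP_t&:=\{(\uv,\vv)\in\Omega:\ F(A_t\uv)=F(A_t'\vv)\}.
\end{align*}
We call $\PP_t$ the \emph{pattern} of $t$. Every solution of \eqref{eq:equal} in
$\Lambda\times\Lambda'$ is of the shape $(A_t\uv,A_t'\vv)$ with
$(\uv,\vv)\in\PP_t$.

\begin{lem}\label{lem:patterns}
The number of distinct patterns is $\ll X^{2n\nu}$.
\end{lem}

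\begin{proof}
Let $\varphi(\uv,\vv)\in\Q^\nu$ be the vector consisting of all monomials of degree
$d$ in $\uv$, followed by all monomials of degree $d$ in $\vv$. The equation
defining $\PP_t$ is a homogeneous linear condition on $\varphi(\uv,\vv)$.
Therefore $\PP_t$ consists of all points of $\Omega$ whose images lie in the span
of $\varphi(\PP_t)$. This span is generated by the images of at most $\nu$ points
of $\Omega$, and $\#\Omega\ll X^{2n}$.
\end{proof}

For a pattern $\PP$, let $\TT(\PP)$ be the set of $t\in\TT$ with $\PP_t=\PP$. We
call $\PP$ \emph{frequent} if $\#\TT(\PP)\geq B^{n-1/2}$. The pattern $\PP$ is
contained in the cone
\[
W(\PP):=\{(\uv,\vv)\in\Cc^{2n}:\ F(A_t\uv)=F(A_t'\vv)\text{ for all }
t\in\TT(\PP)\}.
\]
At most $\nu$ of the defining equations are linearly independent. By B\'ezout's
inequality \cite[Thm. 1]{Heintz}, the degrees of the irreducible components of
$W(\PP)$ add up to at most $d^\nu$. The same is true for each fibre
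\[
W(\PP)_\uv:=\{\vv\in\Cc^n:\ (\uv,\vv)\in W(\PP)\}.
\]
The following lemma is the main point of the proof.

\begin{lem}\label{lem:isolated}
Let $\PP$ be frequent, and let $(\uv_0,\vv_0)\in\PP$. Then $\vv_0$ is an isolated
point of $W(\PP)_{\uv_0}$.
\end{lem}

\begin{proof}
Suppose that $\vv_0$ lies on a component of positive dimension of this fibre. By
intersecting with suitable hyperplanes through $\vv_0$, we obtain an irreducible
curve $\Gamma$ of degree at most $d^\nu$ with
$\vv_0\in\Gamma\subseteq W(\PP)_{\uv_0}$.

For $t\in\TT(\PP)$, the polynomial $F(A_t'\vv)$ has on $\Gamma$ the constant value
$F(A_t\uv_0)$, which is non-zero. So none of the linear functions
\[
f_{i,t}(\vv):=\ell_i(A_t'\vv)\qquad(i=1,\ldots,r)
\]
has a zero on $\Gamma$. View them as rational functions on the smooth projective
model of $\Gamma$. Their divisors are supported on the points at infinity, of
which there are at most $d^\nu$, and each function has at most $d^\nu$ zeros and
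at most $d^\nu$ poles, counted with multiplicity. Hence the number of
possibilities for the tuple of divisors of $f_{1,t},\ldots,f_{r,t}$ is bounded in
terms of $n$ and $d$. So there is a set $\TT'\subseteq\TT(\PP)$ with
\begin{equation}\label{eq:many}
\#\TT'\gg B^{n-1/2}
\end{equation}
such that $f_{i,t}/f_{i,t'}$ is constant on $\Gamma$ for all $i$ and all
$t,t'\in\TT'$.

A form of positive degree cannot be a non-zero constant on a line through the
origin. So we can choose $\vv_1\in\Gamma$ not proportional to $\vv_0$. The numbers
\[
\tau_i:=\frac{\ell_i(A_t'\vv_1)}{\ell_i(A_t'\vv_0)}\qquad(i=1,\ldots,r)
\]
do not depend on $t\in\TT'$. They are not all equal, since $\rank\LL=n$ and $A_t'$
is invertible. As $\LL$ is connected, Lemma \ref{lem:tau} shows that $U_\tau$ is a
proper subspace of $\Cc^n$.

For every $t=(q,\Lambda,\Lambda')\in\TT'$, the point $\zv=A_t'\vv_0$ is a non-zero
integral point of $U_\tau$ of norm $\ll BX$. There are $\ll(BX)^{n-1}$ such points.
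Each of them arises from $\ll B^\epsilon$ triples, because $q$ divides the non-zero
integer $F(\zv)$ and $\#\FF_q\ll B^\epsilon$. By \eqref{eq:param} we obtain
\[
\#\TT'\ll B^{n-1+2\eta+\epsilon}.
\]
Since $\eta<1/16$, this contradicts \eqref{eq:many} for large $B$.
\end{proof}

\begin{lem}\label{lem:frequent}
Let $t\in\TT$ have a frequent pattern $\PP$. Then the number of
$(\uv,\vv)\in\PP$ such that $A_t\uv$ and $A_t'\vv$ are inequivalent is
$\ll X^{n-1/2+\epsilon}$.
\end{lem}

\begin{proof}
It suffices to count the points on one irreducible component $W$ of $W(\PP)$ that
meets $\PP$. By Lemma \ref{lem:isolated}, some fibre of the projection
$W\to\Cc^n$, $(\uv,\vv)\mapsto\uv$, has an isolated point. Hence $\dim W\leq n$.
If $\dim W<n$ or $\deg W\geq2$, then Proposition \ref{prop:pila} gives the required
bound.

In the remaining case $W$ is a linear subspace of dimension $n$, because it has
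degree $1$ and is a component of a cone. If $W$ is not spanned by its rational
points, then it contains $\ll X^{n-1}$ points of $\Omega$. Suppose that it is so
spanned. The projection is injective on $W$, so $W$ is the graph of a linear map
$\uv\mapsto J\uv$ with rational coefficients, and
$F(A_t\uv)=F(A_t'J\uv)$ identically in $\uv$. Thus $\sigma:=A_t'JA_t^{-1}$ satisfies
$F\circ\sigma=F$. It is invertible, since $F$ has no non-trivial rational zero. So
$\sigma\in\Aut F$, and $A_t'\vv=\sigma A_t\uv$ for every $(\uv,\vv)\in W$. Hence $W$
contains none of the points to be counted.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pauc}]
Consider the solutions of \eqref{eq:equal} for which $F(\xv)$ has a square-free
divisor $q\in[Q,2Q)$. For each of them, both $\xv$ and $\yv$ lie in lattices from
$\FF_q$. By Lemmas \ref{lem:unbal} and \ref{lem:div}, there are
$\ll B^{n+\epsilon}Y^{-1/4}$ solutions for which one of these lattices is
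unbalanced. Every other solution comes from a triple $t\in\TT$ and a point
of $\PP_t$.

By Lemma \ref{lem:patterns}, \eqref{eq:param} and \eqref{eq:eta}, the triples whose
pattern is not frequent give
\[
\ll X^{2n\nu}\cdot B^{n-1/2}\cdot X^{2n}\ll B^{n-1/2+4\eta(\nu+1)}=B^{n-1/4}
\]
solutions. By Lemma \ref{lem:frequent} and \eqref{eq:param}, the triples with a
frequent pattern give
\[
\ll B^\epsilon QX^{n-1/2}=B^{n+\epsilon}Y^{1/4}X^{-1/2}\leq B^{n+\epsilon}Y^{-1/4}
\]
solutions. Since $Y\gg B^{\delta/n}$, the total is
$\ll B^{n-\delta/(4n)+\epsilon}$. We take $\epsilon$ small in terms of $\delta$ and
sum over the $\ll\log B$ values of $Q$.
\end{proof}

\section{Proofs of Corollary \ref{cor:smooth} and Theorem
\ref{thm:unique}}\label{sec:unique}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
Let $q_0$ be the product of the distinct primes dividing $F(\xv)$. If
$q_0\geq B^{n-\eta}$, then by multiplying these primes one at a time we reach a
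square-free divisor between $B^{n-\eta}$ and $B^{n-\eta/2}$. For these solutions
we apply Theorem \ref{thm:pauc} with $\delta=\eta/2$.

For given $q_0<B^{n-\eta}$, the number of integers $h$ with $0<|h|\ll B^d$ that are
composed of primes dividing $q_0$ is
\[
\ll B^{d\epsilon}\prod_{p\mid q_0}(1-p^{-\epsilon})^{-1}\ll B^{(d+1)\epsilon}.
\]
So by Lemma \ref{lem:div} the number of remaining solutions is
$\ll B^{n-\eta/2}$.
\end{proof}

For the proof of Theorem \ref{thm:unique} we have to know that divisors of the
size required in Theorem \ref{thm:pauc} occur often.

\begin{lem}\label{lem:often}
Let $F$ be as in Theorem \ref{thm:pauc}. Let $\DD$ be the set of non-zero
$\xv\in\BB(B)$ such that $F(\xv)$ has a prime factor in the interval
$I:=[B^{n-2\eta/3},B^{n-\eta/3}]$. Then $\#\DD\gg B^n$.
\end{lem}

\begin{proof}
Let $p\in I$ split completely in $K$, and let $\fp$ lie above $p$. Then
$O_K/\fp$ has $p$ elements. So $\ell_1$ has the same residue modulo $\fp$ at no
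fewer than $B^n/p$ integral points of $[0,B]^n$. Subtracting one of these points
from the others, we obtain at least $B^n/p-1\geq B^n/(2p)$ non-zero points
$\xv\in\BB(B)$ with $\fp\mid\ell_1(\xv)$. As $p$ is large, they satisfy
$p\mid F(\xv)$.

By Chebotarev's Density Theorem, the sum of $1/p$ over these primes is $\gg1$. On
the other hand $0<|F(\xv)|\ll B^d$, so each $\xv$ is obtained from $\ll1$ primes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
The upper bound follows from Theorem \ref{B}. Since $F$ is of finite type, it has
no non-trivial rational zero, so Theorem \ref{thm:pauc} applies. Further, $\LL$ is
connected and has rank $n\geq2$, so it contains no isolated form, and Theorem
\ref{thm:tight} applies as well.

Take for $B$ a constant multiple of $Z^{1/d}$ such that $|F|\leq Z$ on $\BB(B)$, and
put $B_1:=B\log B$. For fixed $H$, the number of $\yv\in\Z^n$ with
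$|F(\yv)|\leq Z$ and $\|\yv\|\leq HZ^{1/d}$ is asymptotic to $V_HZ^{n/d}$, where
$V_H$ is the volume of $\{\yv\in\R^n:|F(\yv)|\leq1,\ \|\yv\|\leq H\}$. We have
$V_H\to V(F)$ as $H\to\infty$. So Theorem \ref{B} implies
\begin{equation}\label{eq:far}
\#\{\yv\in\Z^n:\ |F(\yv)|\leq Z,\ \|\yv\|>B_1\}=o(B^n).
\end{equation}

Let $\DD$ be as in Lemma \ref{lem:often}. We apply Theorem \ref{thm:tight} with
$\rho$ so small that $\#(\DD\cap\GG)\gg B^n$. From $\DD\cap\GG$ we remove first
the points $\xv$ such that $F(\xv)=F(\yv)$ for some $\yv$ with $\|\yv\|>B_1$. Each
$\yv$ is responsible for at most $T$ points, so by \eqref{eq:far} we lose $o(B^n)$
points. Next we remove the points $\xv$ such that $F(\xv)=F(\yv)$ for some
$\yv\in\BB(B_1)$ inequivalent to $\xv$. Since
$I\subseteq[B_1^{n-\eta},B_1^{n-\eta/4}]$, Theorem \ref{thm:pauc} shows that we lose
$\ll B_1^{n-\eta/(20n)}=o(B^n)$ points.

There remain $\gg B^n$ points. At each of them the value of $F$ is essentially
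represented, and no value occurs more than $T$ times. Hence
$R_F^*(Z)\gg B^n\gg Z^{n/d}$.
\end{proof}

\section{Applications to norm forms and to discriminants}\label{sec:appl}

Let $\omega_1=1,\omega_2,\ldots,\omega_n$ be algebraic integers that are linearly
independent over $\Q$ and generate a number field $E$ of degree $d>n\geq2$. Consider
the incomplete norm form
\begin{equation}\label{eq:norm}
F=N_{E/\Q}(\omega_1X_1+\cdots+\omega_nX_n).
\end{equation}
It is called \emph{non-degenerate} if the $\Q$-span of the $\omega_i$ contains no
set $\alpha E'$, where $\alpha\in E^*$ and $E'$ is a subfield of $E$ that is neither
$\Q$ nor imaginary quadratic. Schmidt \cite{Schmidt} proved that a non-degenerate
norm form takes each value only finitely often on $\Z^n$. In other words, it is of
finite type.

\begin{cor}\label{cor:norm}
Let $F$ be given by \eqref{eq:norm}.
\begin{itemize}
\item[(i)] We have $M_F(B)\asymp B^n$ and $R_F(Z)\gg Z^{n/d}$.
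\item[(ii)] If $F$ is non-degenerate, then $R_F(Z)\asymp Z^{n/d}$.
\item[(iii)] If $E$ has no subfields other than $\Q$ and $E$, then also
$R_F^*(Z)\asymp Z^{n/d}$.
\end{itemize}
\end{cor}

\begin{proof}
The $d$ conjugates of $\omega_1X_1+\cdots+\omega_nX_n$ are pairwise
non-proportional and have rank $n$. If one of them were isolated, then all would
be, and we would have $d=n$. So Theorem \ref{thm:class} gives (i), and (ii) follows
with Theorem \ref{B}.

In case (iii) the form is non-degenerate, and the Galois group acts primitively on
$\LL$. The components of $\LL$ are its maximal connected subsets, so they are
permuted by the Galois group. As none of them consists of a single form, there is
only one. Now apply Theorem \ref{thm:unique}.
\end{proof}

For example, the norm of $x_1+x_2\sqrt[5]{2}+x_3\sqrt[5]{4}$ represents
$\asymp Z^{3/5}$ integers of absolute value at most $Z$.

Now let $E$ be any number field of degree $k\geq3$. For $\alpha\in O_E$ with
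conjugates $\alpha^{(1)},\ldots,\alpha^{(k)}$, put
$D(\alpha):=\prod_{i<j}(\alpha^{(i)}-\alpha^{(j)})^2$. This discriminant does not
change if $\alpha$ is replaced by
\begin{equation}\label{eq:triv}
\pm g(\alpha)+a,\qquad\text{where } g\in\Aut(E/\Q),\ a\in\Z.
\end{equation}

\begin{cor}\label{cor:disc}
The number of integers of absolute value at most $Z$ that are discriminants of
elements of $O_E$ is $\gg_EZ^{1/k}$. If $E$ has no subfields other than $\Q$ and
$E$, then this number is $\asymp_EZ^{1/k}$, and a positive proportion of these
integers determine $\alpha$ up to the substitutions \eqref{eq:triv}.
\end{cor}

\begin{proof}
Choose an integral basis $1,\omega_1,\ldots,\omega_{k-1}$ of $E$, and let
$F:=D(\omega_1X_1+\cdots+\omega_{k-1}X_{k-1})$. Here $n=k-1$ and $d=k(k-1)$. The
embeddings of $E$ identify $\Cc^n$ with $\Cc^k/\Cc(1,\ldots,1)$, and the linear
factors of $F$ become the differences $z_i-z_j$ with $i<j$. These have rank $n$.
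If they are divided into two parts whose spans meet only in $0$, then the three
differences formed from any three indices lie in the same part, and so one part is
empty. Thus $\LL$ is connected, and the first assertion follows from Theorem
\ref{thm:class}.

Assume that $E$ has no proper subfield other than $\Q$. Then $F$ has no non-trivial
rational zero. By results of Birch and Merriman \cite{BM} and Gy\H{o}ry
\cite{Gyory}, there are up to translation by rational integers only finitely many
$\alpha\in O_E$ of given non-zero discriminant. So $F$ is of finite type, and
Theorems \ref{B} and \ref{thm:unique} apply. It remains to determine $\Aut F$.

Let $\sigma\in\Aut F$. It permutes the hyperplanes $z_i=z_j$. The lines through
the origin that lie in the largest number of these hyperplanes are the $k$ lines
spanned by the images of the unit vectors. So $\sigma$ permutes these lines. They
form a projective frame, and hence $\sigma=\lambda\pi$ with an algebraic number
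$\lambda$ and a permutation $\pi$ of the coordinates, both uniquely determined. As
$\sigma$ is defined over $\Q$, it follows that $\lambda\in\Q$, and that $\pi$
commutes with the action of the Galois group on the embeddings of $E$. So $\pi$ is
induced by an automorphism of $E$. Finally $\lambda^d=1$, whence $\lambda=\pm1$.
\end{proof}

\section{Additional comments}\label{sec:comments}

Theorems \ref{thm:class} and \ref{thm:EM} settle the question of the order of
magnitude, but for $n\geq3$ they fall short of an asymptotic formula like that of
Stewart and Xiao. For a form of finite type with connected $\LL$, one expects that
\[
R_F^*(Z)\sim R_F(Z)\sim C_FZ^{n/d}\qquad\text{as }Z\to\infty,
\]
with some $C_F>0$. What is missing is a bound $o(B^n)$ for the number of all points
$\xv$ that occur in solutions of \eqref{eq:equal}. Our proof of Theorem
\ref{thm:pauc} needs a divisor $q$ close to $B^n$. If $q$ is much smaller, then
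Lemma \ref{lem:patterns} allows more patterns than there are lattices. If $q$ is
larger, then the bound for the number of lattices already exceeds $B^n$. In
particular, Theorem \ref{thm:pauc} says nothing about values that are the product
of a small factor and a few primes larger than $B^n$.

The missing bound concerns rational points on the hypersurface $F(\xv)=F(\yv)$,
and is related to the conjectures of Batyrev and Manin and of Vojta. Proofs of
Vojta's conjecture have been announced very recently; see the account in
\cite{announce}. We have not examined their consequences for this problem, and
nothing above depends on them.

\end{document}
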